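# Simply connected Kähler–Einstein manifolds with negative holomorphic curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact, simply connected Kähler–Einstein manifolds of negative holomorphic sectional curvature in every even complex dimension. In every dimension $n\ge2$ we also construct compact, simply connected Kähler manifolds with $-3<H<-\frac16$.

*MS Classification:* 53C55, 53C25, 32Q05, 32Q20. *Key words and phrases:* holomorphic sectional curvature, Kähler–Einstein metric, pinching, Lie ball, reflection group.

**0. Introduction.** This paper concerns the holomorphic sectional curvature $H(X)=R(X,JX,JX,X)$, $|X|=1$, of compact, simply connected Kähler manifolds. Such a manifold cannot have constant negative $H$. We show that it can nevertheless be Einstein with $H<0$. We construct infinitely many compact, simply connected Kähler–Einstein surfaces with Ricci form $\rho=-2\omega$ and
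$$-3<H<-\tfrac16,$$
and products give Einstein examples in all even dimensions (Theorem 8.1). Without the Einstein condition we obtain the same two bounds in every dimension $n\ge 2$ (Theorem 8.2). All dimensions are complex.

Ganchev and Mihova [G-M] relaxed the constancy of $H$ by letting it depend on the angle with a complex line field. The compact, simply connected manifolds of this kind (QCH manifolds) which occur in Jelonek's classification [J] are covered by rational curves, so they never have $H<0$. Their metrics are built on circle bundles from one function of one variable. We use a similar construction in which the transverse complex structure is also allowed to vary. This adds a shear term to the curvature formula.

By [W-Y] and [T-Y], a compact Kähler manifold with $H<0$ has ample canonical bundle and hence a Kähler–Einstein metric. These results give no sign for the holomorphic curvature of that metric. The compact Kähler–Einstein manifolds previously known to have $H<0$ are, to our knowledge, the quotients of bounded symmetric domains, the branched covers of ball quotients of Guenancia and Hamenstädt [G-H], and manifolds locally isometric to products of these. All of them are aspherical. Mohsen [Mo] found simply connected complete intersections whose induced metrics have negative bisectional curvature, but these metrics are not Einstein [Ha]. As for pinching, $-1\le H\le-\frac23$ implies nonpositive sectional curvature [B-G], and so forces an infinite fundamental group. Theorem 8.2 shows that $\frac23$ cannot be replaced by $\frac1{18}$ in any dimension $n\ge2$.

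Our manifolds are quotients of the Lie ball by cocompact reflection groups whose mirrors are far apart. In Sections 1–5 we find a metric on the quotient of the Lie ball by one reflection and estimate its curvature. For $n=2$ this quotient is the symmetrized bidisc and the metric is Einstein. The Bergman metric of that domain was shown to have $H<0$ by Cho and Yuan [C-Y]. Our ansatz is a noncompact relative of those in [St] and [D-S]. In Section 6 we insert the model along every mirror and correct the result to an Einstein metric. This scheme goes back to [M-S] and [G-T], and was used for Einstein metrics on branched covers in [F-P] and [G-H]. Finally, simple connectivity comes from the theorems of Armstrong and Margulis. For related uses of elements with fixed points see [Sa] and [H-W].

**1. Adapted frames on the Lie ball.** Let $n\ge2$. Denote by $Z\cdot W$ a scalar product of signature $(n,2)$ on $\mathbb R^{n+2}$, extended bilinearly to $\mathbb C^{n+2}$. The Lie ball $\mathcal D$ is one of the two components of
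$$\{[Z]\in\mathbb{CP}^{n+1}: Z\cdot Z=0,\ Z\cdot\bar Z<0\}.$$
With the metric $\omega_*=-i\partial\bar\partial\log(-Z\cdot\bar Z)$ it is the Hermitian symmetric space of $SO_0(n,2)$. Distances in $\mathcal D$ refer to $\omega_*$.

Fix a real vector $\nu$ with $\nu\cdot\nu=1$. The reflection $r$ in $\nu^\perp$ acts holomorphically on $\mathcal D$, with fixed set the totally geodesic hypersurface $\mathcal D_0=\{Z\cdot\nu=0\}$. A *reflection* of $\mathcal D$ is a conjugate of $r$ in $\operatorname{Aut}\mathcal D$, and its fixed set is its *mirror*. A reflection is determined by its mirror.

Let $G=SO_0(n-1,2)$ act on $\nu^\perp$. Consider a $G$-orbit of frames $(\epsilon,f_1,\dots,f_{n-1})$, where $[\epsilon]\in\mathcal D_0$, $\epsilon\cdot\bar\epsilon=-1$, and the $f_j$ are real, orthonormal and orthogonal to $\epsilon,\nu$. Indices $j,l,p$ run from $1$ to $n-1$, and repeated indices are summed. We have
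$$d\epsilon=-i\eta\,\epsilon+\theta^jf_j,\qquad df_j=\bar\theta^j\epsilon+\theta^j\bar\epsilon+\mu^l_jf_l,$$
with $\eta$ real and $(\mu^l_j)$ real and skew. Differentiation gives
$$\begin{gathered}d\eta=i\theta^j\wedge\bar\theta^j,\qquad d\theta^j=-i\eta\wedge\theta^j-\mu^j_l\wedge\theta^l,\\ d\mu^j_l+\mu^j_p\wedge\mu^p_l=-\theta^j\wedge\bar\theta^l-\bar\theta^j\wedge\theta^l.\end{gathered}\tag{1.1}$$

For $0\le x<1$ put
$$Z=\epsilon+x\bar\epsilon+\sqrt{2x}\,\nu.\tag{1.2}$$
As $x$ varies, $[Z]$ runs along a geodesic ray normal to $\mathcal D_0$. The group $G$ is transitive on the unit normal vectors of $\mathcal D_0$. Thus (1.2), for $x>0$, defines a principal $SO(n-1)$-bundle over $\mathcal D\setminus\mathcal D_0$, and $x$ is an increasing function of the distance from $\mathcal D_0$. We pull back all forms by local sections of this bundle. Let
$$s=\log x,\qquad y=x^2,\qquad k=\frac{1+x^2}{1-x^2},\qquad m=\frac{2x}{1-x^2}.$$
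A prime denotes $d/ds$, so that $k'=m^2$ and $m'=km$. Define
$$\zeta=\tfrac12ds+i\eta,\qquad \psi^j=\frac{\theta^j+x\bar\theta^j}{\sqrt{1-x^2}}.$$
Since
$$dZ=-i\eta Z+\zeta(2x\bar\epsilon+\sqrt{2x}\,\nu)+\sqrt{1-x^2}\,\psi^jf_j,$$
the forms $\zeta,\psi^j$ are a basis of $(1,0)$-forms. From (1.1) we get
$$\begin{gathered}d\zeta=-\psi^j\wedge\bar\psi^j,\qquad d\psi^j=m\zeta\wedge\bar\psi^j-ik\eta\wedge\psi^j-\mu^j_l\wedge\psi^l,\\ d\mu^j_l+\mu^j_p\wedge\mu^p_l=-k(\psi^j\wedge\bar\psi^l+\bar\psi^j\wedge\psi^l)+m(\psi^j\wedge\psi^l+\bar\psi^j\wedge\bar\psi^l).\end{gathered}\tag{1.3}$$

For a function $F(s)$ we have $\bar\partial F=F'\bar\zeta$, and so
$$i\partial\bar\partial F=d(F'\eta).\tag{1.4}$$
Every function $\tau(s)>0$ with $\varphi=\tau'>0$ defines a $G$-invariant Kähler metric on $\mathcal D\setminus\mathcal D_0$:
$$\omega_\tau=d(\tau\eta)=i\varphi\,\zeta\wedge\bar\zeta+i\tau\,\psi^j\wedge\bar\psi^j.\tag{1.5}$$
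The symmetric metric is of this form. Indeed, put
$$\varphi_*=\frac{|Z\cdot\nu|^2}{-Z\cdot\bar Z}=\frac{2x}{(1-x)^2},\qquad \tau_*=(\log\varphi_*)'=k+m.\tag{1.6}$$
Then $\omega_*=i\partial\bar\partial\log\varphi_*=\omega_{\tau_*}$ and $\tau_*'=\varphi_*=m\tau_*$.

**2. Curvature tensor of an invariant metric.** For the metric (1.5) let
$$h=\frac{\varphi'}\varphi,\qquad \ell=k+\frac\varphi\tau,\qquad u=\frac\varphi{\tau^2},\qquad v=\frac{m^2}\varphi,\qquad w=\frac k\tau.$$
Note that $\sqrt{uv}=m/\tau$. We use the unitary coframe $e^0=\sqrt\varphi\,\zeta$, $e^j=\sqrt\tau\,\psi^j$. For a unit $(1,0)$-vector with components $\xi^0,\xi^j$ we write
$$a=|\xi^0|^2,\qquad b=\sum|\xi^j|^2=1-a,\qquad z=\sum(\xi^j)^2.$$
Thus $|z|\le b$.

**Lemma 2.1.** *The Ricci form and the holomorphic sectional curvature of $\omega_\tau$ are*
$$\rho=-d\big((h+(n-1)\ell)\eta\big),\tag{2.1}$$
$$H=Aa^2+4Bab-2(w+u)b^2+(w+v)|z|^2+2N\operatorname{Re}\big((\xi^0)^2\bar z\big),\tag{2.2}$$
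*where*
$$A=-\frac{h'}\varphi,\qquad B=-\frac h\tau+u-v,\qquad N=\frac{m(2\ell-h)}\varphi.$$

*Proof.* By (1.3) and the relation $\frac12ds=\zeta-i\eta$,
$$de^0=-ih\eta\wedge e^0-\sqrt u\,e^j\wedge\bar e^j,$$
$$de^j=e^0\wedge(\sqrt u\,e^j+\sqrt v\,\bar e^j)-i\ell\eta\wedge e^j-\mu^j_l\wedge e^l.$$
Hence the skew-Hermitian connection matrix $\varpi$, determined by $de=-\varpi\wedge e$, has entries
$$\varpi^0_0=ih\eta,\qquad \varpi^j_0=\sqrt u\,e^j+\sqrt v\,\bar e^j,\qquad \varpi^j_l=i\ell\eta\,\delta^j_l+\mu^j_l.$$
Put $\Omega=d\varpi+\varpi\wedge\varpi$. Then $\rho=i\operatorname{tr}\Omega=i\,d\operatorname{tr}\varpi$, which is (2.1).

Using (1.3), the identity $i\,ds\wedge\eta=-\zeta\wedge\bar\zeta$ and the identity $\ell'=-\varphi B$, we find
$$\Omega^0_0=A\,e^0\wedge\bar e^0+B\,e^p\wedge\bar e^p,$$
$$\Omega^j_l=\delta^j_l\big(B\,e^0\wedge\bar e^0-(w+u)e^p\wedge\bar e^p\big)-(w+u)e^j\wedge\bar e^l-(w+v)\bar e^j\wedge e^l.$$
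The remaining entries are
$$\Omega^j_0=d\varpi^j_0+i(\ell-h)\eta\wedge\varpi^j_0+\mu^j_l\wedge\varpi^l_0.$$
Here the terms containing $\mu$ cancel, and the $(1,1)$-form that is left is a combination of $e^j\wedge\bar e^0$ and $e^0\wedge\bar e^j$. By the Kähler symmetries the first coefficient is $B$. Since $(\sqrt v)'=\sqrt v(k-\frac h2)$ and $i\eta=(e^0-\bar e^0)/(2\sqrt\varphi)$, the second is
$$\sqrt{\frac v\varphi}\left[\Big(k-\frac h2\Big)+\frac\varphi\tau+\frac\ell2+\frac{\ell-h}2\right]=N.$$
Evaluating $\Omega$ on $(\xi,\bar\xi)$ and contracting with $\xi$ and $\bar\xi$ gives (2.2). ♦

For $\tau=\tau_*$ we have $h=\ell=\tau_*$, $A=B=-1$, $N=1$ and $w+u=w+v=1$. We recover the known formulas
$$\rho_*=-n\omega_*,\qquad H_*=-2+|(\xi^0)^2+z|^2\in[-2,-1].\tag{2.3}$$
When $n=2$ we have $|z|=b$. Then (2.2) is the curvature of a QCH metric, apart from the shear term containing $N$.

**3. The quotient by one reflection.** Write $Z=Z'+(Z\cdot\nu)\nu$. The map $[Z]\mapsto[Z']$ is a double cover of $\mathbb{CP}^n$ by the quadric, with deck transformation $r$. It identifies $S=\mathcal D/\langle r\rangle$ with an open subset of $\mathbb{CP}^n$. The image of $\mathcal D_0$ is the smooth divisor $D=\{Q=0\}$, where $Q=Z'\cdot Z'$.

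**Lemma 3.1.** *Suppose that $\tau$ is a smooth function of $y\in[0,1)$, with $\tau>0$ and $d\tau/dy>0$ on this interval. Then $\omega_\tau$ extends to a smooth Kähler metric on $S$.*

*Proof.* Let $E=-Z'\cdot\bar Z'$. By (1.2), $E>0$ on $S$ and
$$\frac{|Q|^2}{E^2}=\frac{4y}{(1+y)^2}.$$
Hence $y$ is smooth on $S$, and locally it is $|Q|^2$ times a positive smooth function. By (1.4), off $D$ we have
$$d\eta=\tfrac12i\partial\bar\partial\log y=i\partial\bar\partial\log\frac{1+y}E.$$
So $d\eta$ extends smoothly to $S$. It is semipositive by (1.3), and its restriction to $D$ is the symmetric metric of $\mathcal D_0$.

Define a smooth function $\Phi(y)$ by $2y\,d\Phi/dy=\tau(y)-\tau(0)$. Then
$$\omega_\tau=\tau(0)\,d\eta+i\partial\bar\partial\Phi(y).$$
At points of $D$ the last term is a positive multiple of $i\,dQ\wedge d\bar Q$. The two summands are semipositive there and have no common null vector, so their sum is positive definite. ♦

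**4. Solution of the Einstein equation.** For $n=2$, formula (2.1) shows that $\rho=-2\omega_\tau$ whenever
$$h+\ell=2\tau,\qquad\text{equivalently}\qquad (\log(m\varphi\tau))'=2\tau.\tag{4.1}$$
This equation does not contain $n$, and we shall use the same solution in every dimension.

Introduce a parameter $t$ by $dt=\tau\,ds$, denote $d/dt$ by a dot, and put
$$\alpha=3w+u-2,\qquad \beta=2-w-3u,\qquad \gamma=v-w.$$
For a solution of (4.1) we have $h/\tau=2-w-u$. Therefore
$$\dot u=u\beta,\qquad \dot v=v\alpha,\qquad \dot w=u\gamma.\tag{4.2}$$
With $\delta=\beta+3\gamma$ it follows that
$$\dot\alpha=u\delta,\qquad \dot\delta=3v\alpha-3u\delta+5u\gamma,\qquad \dot\gamma=v\alpha-u\gamma.\tag{4.3}$$

**Proposition 4.1.** *Equation (4.1) has a solution on $-\infty<s<0$ which satisfies the assumptions of Lemma 3.1 and has the following properties. As $y$ goes from $0$ to $1$, the function $u$ increases from $0$ to $\frac12$, the function $v$ increases strictly from a value $v_0>\frac29$ to $\frac12$, and $w$ decreases from $\frac23$ to $\frac12$. Moreover $\alpha\ge0$.*

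*Proof.* We first solve the equation near $y=0$. Since $\varphi=2y\tau_y$, we have $m\varphi\tau=4y^{3/2}\tau\tau_y/(1-y)$. So (4.1), with $\tau(0)=\frac32$ and $\tau_y(0)=c>0$, becomes
$$\tau_y=\frac{3c}2\cdot\frac{1-y}\tau\,\exp\int_0^y\frac{\tau(\sigma)-\frac32}\sigma\,d\sigma.\tag{4.4}$$
Regard the right side as an operator acting on $\tau_y$. On the unit ball about the constant $c$ in the space of bounded holomorphic functions on $|y|<\varepsilon$, it is a contraction when $\varepsilon$ is small. This gives a real analytic solution depending continuously on $c$. We continue it to its maximal interval, on which $\tau_y>0$ by (4.4).

At $y=0$ we have $u=0$, $w=\frac23$ and $v=v_0:=2/c$. Hence
$$\alpha=0,\qquad \beta=\tfrac43,\qquad \gamma=v_0-\tfrac23,\qquad \delta=3v_0-\tfrac23\qquad\text{at }y=0.$$
The functions $u/y>0$ and $\alpha/y$ are smooth at $y=0$, and $dt=\tau\,dy/(2y)$.

Now view (4.3) as a linear system for $(\alpha,\delta,\gamma)$. For $y>0$ its off-diagonal coefficients are nonnegative, and those carrying $\alpha$ to $\gamma$, $\gamma$ to $\delta$ and $\delta$ to $\alpha$ are positive. Consequently:

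$(*)$ *If $(\alpha,\delta,\gamma)$ is nonzero and lies in the closed positive octant at some $y>0$, then it lies in the open positive octant for all larger $y$. The same holds for the negative octant.*

Let $I_+$ and $I_-$ be the sets of $v_0\in(0,\infty)$ for which the solution enters the open positive and the open negative octant, respectively. They are open by continuous dependence, and disjoint by $(*)$.

If $v_0\ge\frac23$, then $\delta(0)>0$ and so $\alpha_y(0)>0$. Either $\gamma(0)>0$, or $\gamma(0)=0$ and (4.3) gives $\gamma_y(0)>0$. Thus $v_0\in I_+$.

If $v_0\le\frac29$, then $\gamma(0)<0$. Either $\delta(0)<0$, or $\delta(0)=\alpha_y(0)=0$ and (4.3) gives $\delta_y(0)<0$. In both cases $\delta<0$, and hence $\alpha<0$, for small $y>0$. Thus $v_0\in I_-$.

By connectedness there is $v_0\in(\frac29,\frac23)$ outside $I_+\cup I_-$. We fix it and claim that
$$\alpha>0,\qquad\beta>0,\qquad\gamma<0\tag{4.5}$$
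for all $y>0$ in the maximal interval. These inequalities hold for small $y>0$. As long as $\gamma\le0$, we have $\dot\beta=-u\gamma-3u\beta\ge-3u\beta$, so $\beta$ stays positive.

Suppose that $y_1>0$ is the first point at which $\alpha$ or $\gamma$ vanishes. There $(\alpha,\delta,\gamma)\neq0$, because $\delta-3\gamma=\beta>0$. If $\gamma(y_1)=0$, then $\delta>0$ and $\alpha\ge0$ at $y_1$, so $v_0\in I_+$ by $(*)$. If $\alpha(y_1)=0$, then $\dot\alpha\le0$ at $y_1$. Hence $\delta\le0$ and $\gamma\le0$ there, so $v_0\in I_-$. Both conclusions are false, and (4.5) follows.

By (4.2) and (4.5), $u$ and $v$ increase strictly, $w$ decreases, and all three stay in $[0,\frac23]$. Also $d\log\tau/dt=u$. If $t$ were bounded above, then $\tau$, $\varphi=u\tau^2$ and $k=w\tau$ would be bounded. In particular $s$ would stay away from $0$, and the solution could be continued. So $t\to\infty$.

The point $(u,v,w)$ therefore converges to an equilibrium of (4.2) with $u,v>0$. There $\alpha=\beta=\gamma=0$, which gives $u=v=w=\frac12$. Finally $\tau\to\infty$ and $k=w\tau\to\infty$, so $s\to0$. ♦

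**5. The model metric.** From now on $\tau$ is the solution of Proposition 4.1, and $\omega=\omega_\tau$ is the resulting Kähler metric on $S$. For $n=2$ it satisfies $\rho=-2\omega$.

**Proposition 5.1.** *There is $c_0>0$ such that, for every $n\ge2$, the metric $\omega$ satisfies*
$$-3+c_0\le H\le-\tfrac16-c_0.$$

*Proof.* By continuity it suffices to work off $D$. Put $\kappa=w-v+2u$. Substituting (4.1) in Lemma 2.1 gives
$$A=-\kappa,\qquad B=\kappa-2,\qquad N=\sqrt{v/u}\,(\alpha+2u).$$
On the compact closure of the curve $(u,v,w)$ we have
$$0\le u\le\tfrac12,\qquad \tfrac29\le v\le\tfrac12\le w\le\tfrac23,\qquad 0\le\alpha\le u.$$
The inequality $\alpha\ge0$ means $w\ge(2-u)/3$. It follows that
$$\tfrac16+\tfrac53u\le\kappa\le\tfrac{13}9,\qquad 0\le N\le3\sqrt{uv}\le\tfrac32\sqrt{2u}\le\tfrac32.\tag{5.1}$$
At the only point with $u=0$ we have $\kappa=\frac23-v_0>\frac16$. So $\kappa_0=\min\kappa>\frac16$.

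Use $|z|\le b$ and $ab\le\frac14$ in (2.2). We obtain
$$H\le-\kappa(a+b)^2+(6\kappa-8+2N)ab\le\max\Big\{-\kappa,\frac{\kappa+N-4}2\Big\}\le\max\Big\{-\kappa_0,-\frac{19}{36}\Big\}.$$
This proves the upper bound.

In the other direction, (2.2) gives
$$-H\le\kappa a^2+(8-4\kappa+2N)ab+2(w+u)b^2.$$
By (5.1),
$$8-4\kappa+2N\le\tfrac{22}3+3\sqrt{2u}-\tfrac{10}3(2u)\le\tfrac{22}3+\tfrac{27}{40}=\tfrac{961}{120}.$$
Since $2(w+u)\le\frac73$, we conclude that
$$H+3=H+3(a+b)^2\ge\tfrac{14}9a^2-\tfrac{241}{120}ab+\tfrac23b^2.$$
The last quadratic form is positive definite, because $(241/120)^2<112/27$. ♦

Next we compare $\omega$ with $\omega_*$ far from the mirror. Put
$$\lambda=\log\varphi_*,\qquad F=\frac12\log\frac{\varphi\tau}{\varphi_*\tau_*}.$$
The function $\lambda$ increases from $-\infty$ to $\infty$ with the distance from $\mathcal D_0$. We set $\lambda=-\infty$ on $\mathcal D_0$.

**Lemma 5.2.** *On $\mathcal D\setminus\mathcal D_0$ we have $\omega=\omega_*+i\partial\bar\partial F$, and for $n=2$ also $\omega^2=e^{2F}\omega_*^2$. On $\{\lambda\ge0\}$ the covariant derivatives of $\lambda$ of each positive order are bounded with respect to $\omega_*$. The function $F$ and each of its covariant derivatives tend to zero uniformly as $\lambda\to\infty$.*

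*Proof.* Both $\tau$ and $\tau_*$ satisfy (4.1), so $F'=\tau-\tau_*$. The first sentence now follows from (1.4) and (1.5).

Fix $o\in\mathcal D$, and move it by an element of $SO_0(n,2)$ to a given point $q$ with $\lambda(q)\ge0$. The pull-back of $\lambda$ is
$$\log\frac{|Z\cdot\tilde\nu|^2}{-Z\cdot\bar Z}$$
for some real $\tilde\nu$ with $\tilde\nu\cdot\tilde\nu=1$. Write $\tilde\nu=\nu_++\nu_-$, where $\nu_-$ lies in the negative plane defined by $o$ and $\nu_+$ is orthogonal to that plane. In the associated Euclidean norm,
$$\|\nu_+\|^2=1+\|\nu_-\|^2,\qquad \|\nu_-\|^2=2e^{\lambda(q)}\ge2.$$
Thus $\tilde\nu/\|\nu_-\|$ stays in a compact set of vectors not orthogonal to $o$. Rescaling $\tilde\nu$ changes the pull-back by a constant, so the derivatives of $\lambda$ are bounded as asserted.

Finally, (1.6) gives $\tau_*/\tau=w+\sqrt{uv}$ and $\varphi_*/\varphi=\sqrt{v/u}\;\tau_*/\tau$. Hence
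$$F=-\tfrac14\log\frac vu-\log(w+\sqrt{uv}),\qquad \frac{d\lambda}{dt}=w+\sqrt{uv}.$$
So $F$ is a smooth function of $(u,v,w)$ vanishing at $(\frac12,\frac12,\frac12)$. By (4.2), $d/d\lambda$ acts on such functions as a smooth vector field vanishing at that point. Therefore $d^jF/d\lambda^j\to0$ for every $j\ge0$, and the chain rule completes the proof. ♦

**6. Metrics on compact quotients.** Call a discrete cocompact group $\Gamma\subset\operatorname{Aut}\mathcal D$ *$L$-separated*, where $L>0$, if the following two conditions hold:

(i) every nontrivial element of $\Gamma$ with a fixed point is a reflection;

(ii) distinct mirrors of $\Gamma$ are at distance greater than $L$.

The stabilizer of any point is then trivial or generated by one reflection. Hence $M=\mathcal D/\Gamma$ is a compact complex manifold. Near a mirror, the projection $\mathcal D\to M$ factors through a local biholomorphism from an open subset of $S$.

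**Proposition 6.1.** *For every $n\ge2$ there is $L_0$ with the following property. If $\Gamma$ is $L_0$-separated, then $M=\mathcal D/\Gamma$ has a Kähler metric with $-3<H<-\frac16$. For $n=2$ this metric can be chosen with $\rho=-2\omega$.*

*Proof.* Fix a smooth function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $R\ge3$, and take $L_0$ so large that the tubes $\{\lambda<R+2\}$ about distinct mirrors are disjoint. Put $F_R=\chi(\lambda-R)F$ in each tube and $F_R=0$ elsewhere. Since $F_R$ depends only on the distance from the nearest mirror, the form
$$\omega_R=\omega_*+i\partial\bar\partial F_R$$
is $\Gamma$-invariant. It equals $\omega$ where $\lambda\le R$, so by Lemma 3.1 it descends to a smooth form on all of $M$.

On the rest of $M$, Lemma 5.2 shows that $\omega_R-\omega_*$ tends to zero with all derivatives as $R\to\infty$, uniformly in $\Gamma$. By (2.3) and Proposition 5.1, for all large $R$ the form $\omega_R$ is a Kähler metric with
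$$-3+c_1\le H\le-\tfrac16-c_1,\qquad c_1=\min\{c_0,\tfrac12\}.\tag{6.1}$$
This proves the first assertion.

Now let $n=2$ and put
$$f_R=2F_R-\log(\omega_R^2/\omega_*^2).$$
By Lemma 5.2 this function is supported in the regions $R\le\lambda\le R+1$. It therefore extends smoothly to $M$, and it tends to zero with all derivatives as $R\to\infty$. By (2.3), the Ricci form of $\omega_R$ is $-2\omega_R+i\partial\bar\partial f_R$. So $\omega_R+i\partial\bar\partial\phi$ is Einstein with constant $-2$ provided that it is positive and
$$\log\frac{(\omega_R+i\partial\bar\partial\phi)^2}{\omega_R^2}-2\phi=f_R.\tag{6.2}$$

To solve (6.2) we use charts that are uniform in $R$ and $\Gamma$. The subset $\{\lambda\le1\}$ of $S$ is compact modulo $G$. We cover it by the $G$-translates of finitely many coordinate balls contained in $\{\lambda<2\}$. Around every other point of $\mathcal D$ we use an $SO_0(2,2)$-translate of one fixed coordinate ball, small enough to miss the sets $\{\lambda\le0\}$.

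In this way we obtain local biholomorphisms from the unit ball to $M$, not necessarily injective, such that the images of the half balls cover $M$. By Lemma 5.2, the pull-backs of $\omega_R$ are uniformly equivalent to the Euclidean metric, and their derivatives of each order are uniformly bounded. Let $\|\cdot\|_j$ be the supremum of the $C^{j,1/2}$ norms in these charts. All constants below are independent of $R$ and $\Gamma$.

The linearization of (6.2) at $\phi=0$ is $\mathcal L\phi=\operatorname{tr}_{\omega_R}i\partial\bar\partial\phi-2\phi$, which is invertible on the compact manifold $M$. The maximum principle gives $\sup|\phi|\le\frac12\sup|\mathcal L\phi|$. The interior Schauder estimates then give
$$\|\phi\|_4\le C\|\mathcal L\phi\|_2.$$
Write (6.2) as $\mathcal L\phi+\mathcal Q(\phi)=f_R$. For small $\|\phi_1\|_4$ and $\|\phi_2\|_4$,
$$\|\mathcal Q(\phi_1)-\mathcal Q(\phi_2)\|_2\le C'(\|\phi_1\|_4+\|\phi_2\|_4)\|\phi_1-\phi_2\|_4.$$
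For large $R$, the map $\phi\mapsto\mathcal L^{-1}(f_R-\mathcal Q(\phi))$ is therefore a contraction of the ball $\|\phi\|_4\le2C\|f_R\|_2$. Its fixed point solves (6.2) and is smooth by elliptic regularity.

As $R\to\infty$, the metric $\omega_R+i\partial\bar\partial\phi$ and its curvature differ from those of $\omega_R$ by quantities tending uniformly to zero. By (6.1), it remains to fix $R$ large enough and then to choose $L_0$. ♦

**7. Arithmetic reflection groups.** We use the following two theorems.

*Margulis* ([Ma], Chapter IV). Let $\Lambda$ be an irreducible lattice in a connected semisimple Lie group with finite center, no compact factors and real rank at least two. Then every normal subgroup of $\Lambda$ is central or has finite index.

*Armstrong* [A]. Let a group act properly discontinuously by isometries on a simply connected Riemannian manifold. Then the fundamental group of the orbit space is the quotient of the group by the subgroup generated by the elements with a fixed point.

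**Lemma 7.1.** *For every $n\ge2$ and $L>0$ there is an $L$-separated group $\Gamma$ such that $\mathcal D/\Gamma$ is simply connected. It can be chosen so that some ball of radius $L/4$, at distance at least $L/4$ from all mirrors, embeds in $\mathcal D/\Gamma$.*

*Proof.* Realize the scalar product by the quadratic form
$$-\sqrt2\,(X_1^2+X_2^2)+3X_3^2+X_4^2+\dots+X_{n+2}^2$$
over $\mathbb Q(\sqrt2)$, and let $\nu$ be the last basis vector. The Galois conjugate of this form is positive definite. Hence the group $\Lambda_0$ of matrices in $SO_0(n,2)$ with entries in $\mathbb Z[\sqrt2]$ is a cocompact lattice [B-HC].

This lattice is irreducible. For $n\ge3$ the Lie group is simple. For $n=2$ the discriminant $6$ is not a square in $\mathbb Q(\sqrt2)$, so the special orthogonal group of the form is almost simple over that field.

For an integer $I>n+2$ let $\Lambda$ be the kernel of reduction modulo $2I$ in $\Lambda_0$. By cocompactness, only finitely many conjugacy classes of $\Lambda_0$ contain an element that moves some point by at most $2L$. The group $\Lambda$ is normal in $\Lambda_0$. So for large $I$ every nontrivial element of $\Lambda$ moves every point by more than $2L$. The reflection $r$ normalizes $\Lambda$, and we put $\Gamma_1=\Lambda\cup\Lambda r$.

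Let $g\in\Lambda r$. If $g^2\ne1$, then $g^2\in\Lambda$ shows that $g$ moves every point by more than $L$. If $g^2=1$, then the projection $(1-g)/2$ is congruent to $(1-r)/2$ modulo $I$. Its rank equals its trace, which is congruent to $1$ modulo $I$, so the rank is $1$. Thus $g$ is the linear reflection in some vector. This vector is positive, because $g$ lies in the same component of $O(n,2)$ as $r$. Hence $g$ is a reflection of $\mathcal D$.

If two distinct mirrors were at distance at most $L$, the product of their reflections would be a nontrivial element of $\Lambda$ moving some point by at most $2L$. So $\Gamma_1$ is $L$-separated.

Let $\Gamma$ be the subgroup generated by all reflections in $\Gamma_1$. It is normal in $\Gamma_1$. The cocompact group $\Lambda$ cannot preserve $\mathcal D_0$, so there are two distinct reflections in $\Gamma$. Their product is a noncentral element of $\Gamma\cap\Lambda$. By the theorem of Margulis, $\Gamma\cap\Lambda$ has finite index in $\Lambda$. Thus $\Gamma$ is cocompact and $L$-separated. It is generated by elements with fixed points, so $\mathcal D/\Gamma$ is simply connected by the theorem of Armstrong.

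Finally, take a point at distance $L/2$ from $\mathcal D_0$. It is at distance at least $L/2$ from every mirror, so each nontrivial element of $\Gamma$ moves it by at least $L$. The ball of radius $L/4$ about this point has the required properties. ♦

**8. Simply connected manifolds with negative holomorphic curvature.** We can now prove the main results.

**Theorem 8.1.** *There exist compact, simply connected Kähler–Einstein surfaces, of arbitrarily large Euler characteristic, with*
$$\rho=-2\omega,\qquad -3<H<-\tfrac16.$$
*In every even dimension $n\ge2$ there are infinitely many homotopy types of compact, simply connected Kähler–Einstein manifolds with negative holomorphic sectional curvature.*

*Proof.* Apply Proposition 6.1, with $n=2$, to the groups of Lemma 7.1 with $L\ge L_0$. This gives simply connected surfaces $M$ with the stated curvature.

Keep $R$ fixed and let $L\to\infty$. For large $L$ the embedded ball of Lemma 7.1 lies in the region where $\omega_R=\omega_*$. The Einstein metric is cohomologous to $\omega_R$, so
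$$c_1^2(M)=\pi^{-2}\int_M\omega_R^2\longrightarrow\infty.$$
By the Miyaoka–Yau inequality $c_1^2\le3c_2$, the Euler characteristic also tends to infinity.

A product of $n/2$ such surfaces is simply connected and Kähler–Einstein. For a unit vector with components $X_j$, its holomorphic curvature is $\sum|X_j|^4H_j<0$, where $H_j$ is the holomorphic curvature of the $j$-th factor in the direction of $X_j$. The Euler characteristics of these products are unbounded. ♦

**Theorem 8.2.** *For every $n\ge2$ there exists a compact, simply connected Kähler manifold of dimension $n$ with $-3<H<-\frac16$.*

*Proof.* Apply Proposition 6.1 to a group given by Lemma 7.1 with $L=L_0$. ♦

The same construction applies to a classical family of surfaces.

**Corollary 8.3.** *If the shortest closed geodesic of a compact hyperbolic Riemann surface $\Sigma$ is sufficiently long, then the symmetric square of $\Sigma$ has a Kähler–Einstein metric with $\rho=-2\omega$ and $-3<H<-\frac16$.*

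*Proof.* For $n=2$ the domain $\mathcal D$ is the bidisc, and $r$ exchanges the two factors. Let $\Gamma$ be generated by $\pi_1(\Sigma)\times\pi_1(\Sigma)$ and $r$. A nontrivial element with a fixed point has the form $(z_1,z_2)\mapsto(g^{-1}z_2,gz_1)$ with $g\in\pi_1(\Sigma)$. It is a reflection whose mirror is the graph of $g$. The distance between two such graphs is at least a fixed multiple of the length of the shortest closed geodesic. So Proposition 6.1 applies. ♦

*Remark.* We do not obtain simply connected Einstein examples in odd dimensions, and the ansatz (1.5) cannot supply them. Suppose that a metric as in Lemma 3.1 satisfies $\rho=-n\omega$. By (2.1) we have $\tau(0)=(n+1)/n$. At $D$ this gives $B=-2n/(n+1)-v_0$ with $v_0>0$. The relation $A+(n-1)B=-n$ then yields
$$A=\frac{n(n-3)}{n+1}+(n-1)v_0,$$
which is positive for $n\ge3$.

**References.**

[A] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968), 299–301.

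[B-G] R. L. Bishop, S. I. Goldberg, *On the topology of positively curved Kaehler manifolds*, Tôhoku Math. J. 15 (1963), 359–364.

[B-HC] A. Borel, Harish-Chandra, *Arithmetic subgroups of algebraic groups*, Ann. of Math. 75 (1962), 485–535.

[C-Y] G. Cho, Y. Yuan, *Bergman metric on the symmetrized bidisc and its consequences*, Internat. J. Math. 32 (2021).

[D-S] A. Dancer, I. Strachan, *Kähler–Einstein metrics with SU(2) action*, Math. Proc. Cambridge Philos. Soc. 115 (1994), 513–525.

[F-P] J. Fine, B. Premoselli, *Examples of compact Einstein four-manifolds with negative curvature*, J. Amer. Math. Soc. 33 (2020), 991–1038.

[G-H] H. Guenancia, U. Hamenstädt, *Kähler–Einstein metrics of negative curvature*, arXiv:2503.02838.

[G-M] G. Ganchev, V. Mihova, *Kähler manifolds of quasi-constant holomorphic sectional curvatures*, Cent. Eur. J. Math. 6 (2008), 43–75.

[G-T] M. Gromov, W. Thurston, *Pinching constants for hyperbolic manifolds*, Invent. Math. 89 (1987), 1–12.

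[Ha] J. Hano, *Einstein complete intersections in complex projective space*, Math. Ann. 216 (1975), 197–208.

[H-W] W. Hu, P. Wu, *Projective surfaces with infinite fundamental group and trivial profinite completion*, arXiv:2611.17847.

[J] W. Jelonek, *Kähler manifolds with quasi-constant holomorphic curvature*, arXiv:0806.4708.

[Ma] G. A. Margulis, *Discrete subgroups of semisimple Lie groups*, Springer, Berlin, 1991.

[Mo] J.-P. Mohsen, *Construction of negatively curved complete intersections*, Duke Math. J. 171 (2022), 1843–1878.

[M-S] G. D. Mostow, Y.-T. Siu, *A compact Kähler surface of negative curvature not covered by the ball*, Ann. of Math. 112 (1980), 321–360.

[Sa] G. K. Sankaran, *Fundamental group of locally symmetric varieties*, Manuscripta Math. 90 (1996), 39–48.

[St] M. Stenzel, *Ricci-flat metrics on the complexification of a compact rank one symmetric space*, Manuscripta Math. 80 (1993), 151–163.

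[T-Y] V. Tosatti, X. Yang, *An extension of a theorem of Wu–Yau*, J. Differential Geom. 107 (2017), 573–579.

[W-Y] D. Wu, S.-T. Yau, *Negative holomorphic curvature and positive canonical bundle*, Invent. Math. 204 (2016), 595–604.
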